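\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cG}{\mathcal G}

\title{Finite-time breaking of Rayleigh waves in compressible nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Rayleigh wave of small amplitude steepens as it travels along the traction-free boundary of an elastic solid. Formal expansions and computations going back to the 1980s indicate that it eventually breaks, but the rigorous theory for compressible solids has followed such waves only while they stay regular. We prove that Rayleigh waves can break in the exact equations. The result holds for the Saint Venant-Kirchhoff model with arbitrary Lam\'e constants, and for every isotropic material whose Rayleigh speed changes to first order when the surface is stretched. We construct classical solutions in a half-plane whose initial strain and velocity have size $\eps$ in $H^{2+\sigma}$, and which become singular at time $T_*=T/\eps$. The strain remains of size $\eps$. The second derivatives grow like $(T_*-t)^{-1}$ along a Rayleigh ray, and the singular set is one point of the boundary. The exponent $\sigma>0$ is small, so the initial displacement is $C^{2,\sigma}$ and is not claimed to be $C^\infty$. The proof superposes infinitely many Rayleigh pulses, whose combined effect obeys a Riccati equation that does not depend on the material.
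\end{abstract}

\maketitle
\tableofcontents

\part{General introduction and main results}

\section{Introduction}

Weakly nonlinear Rayleigh waves are described by a nonlocal equation of Burgers type, the \emph{amplitude equation} \cite{La,PT,HIZ,Hu,BC}. Computations with this equation show waves that steepen and form singularities \cite{PT,Hu}, and Hunter \cite{Hu} proved short-time existence for it. That its solutions approximate exact solutions of nonlinear elasticity was shown by Coulombel and Williams \cite{CW} in two space dimensions, and by Wheeler and Williams \cite{WW} for wavetrains in all dimensions.

These theorems hold while the profile is smooth, and they leave open whether the exact solution breaks. Even a singular solution of the amplitude equation would not settle this. At a fixed wavelength the error estimates degenerate before the singular time, and the neglected terms, which include radiation of pressure and shear waves, might arrest the steepening. The known constructions of singularities for the equations considered here rely on bulk waves \cite{Jo,ACY}. In this paper we construct singularities that are produced by Rayleigh waves.

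Let $\Omega=\{(x,y)\in\R^2:y>0\}$. The displacement $u(t,x,y)\in\R^2$ of a hyperelastic solid of unit density with a free surface satisfies
\begin{equation}\label{el}
\begin{split}
&\p_t^2u-\Div W'(\nabla u)=0\text{ in }y>0,\\
&W'(\nabla u)e_2=0\text{ on }y=0.
\end{split}
\end{equation}
Here $W$ is the stored energy as a function of the displacement gradient. We write $\p=(\p_t,\nabla)$.

\begin{ass}\label{iso}
The function $W$ is $C^\infty$ near $0$, $W'(0)=0$, and
\[
W''(0)[H,H]=\lambda(\tr H)^2+\tfrac\mu2|H+H^T|^2,\qquad \mu>0,\quad\lambda+\mu>0.
\]
Moreover $W(\mathsf PH\mathsf P)=W(H)$ for $\mathsf P=\operatorname{diag}(-1,1)$.
\end{ass}

This covers isotropic materials in plane strain. For a small constant matrix $F$, the linearization of \eqref{el} at $\nabla u=F$ carries Rayleigh waves of a speed $c(F)>0$ that is smooth in $F$ (section \ref{modes}). A \emph{Rayleigh ray} of a solution $u$ is a boundary curve $x=\gamma(t)$ with $\dot\gamma=c(\nabla u(t,\gamma,0))$. The next assumption plays the role of genuine nonlinearity. The matrix $H_0$ in it is the stretch along the surface that produces no traction.

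\begin{ass}\label{gnl}
We have $dc(0)[H_0]\ne0$, where $H_0=\operatorname{diag}\big(1,-\frac{\lambda}{\lambda+2\mu}\big)$.
\end{ass}

Our main result is the following.

\begin{theorem}\label{main}
Under Assumptions \ref{iso} and \ref{gnl} there are positive constants $\sigma,\eps_*,T,C$ such that for every $\eps\in(0,\eps_*]$ the problem \eqref{el} has a solution
\[
u\in C^2([0,T_*)\times\overline\Omega),\qquad \p u\in C([0,T_*);H^{2+\sigma}(\Omega)),\qquad T_*=T/\eps,
\]
with these properties.

(a) The data are small and the strain stays small:
\[
\|\p u(0)\|_{H^{2+\sigma}}\le C\eps,\qquad \sup_{t<T_*}\|\p u(t)\|_{C^{1/2}}\le C\eps.
\]

(b) There is a Rayleigh ray $\gamma$ with $\gamma(T_*)=0$ along which
\begin{equation}\label{rate}
\Big|(T_*-t)\,\p_x\big[c(\nabla u)\big](t,\gamma(t),0)+\frac45\Big|\le\frac1{50}\quad\text{for }0\le t<T_*,
\end{equation}
and $C^{-1}\le (T_*-t)\|\p^2u(t)\|_{L^\infty}\le C$.

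(c) The second derivatives of $u$ extend continuously to every point $(T_*,x,y)$ with $(x,y)\neq(0,0)$.
\end{theorem}

Classical solutions of finite energy and small strain are unique by Lemma \ref{energy}, so these data have no such solution beyond $T_*$. Rescaling gives a result at lower regularity.

\begin{cor}\label{cor}
Let $1\le s<3$ and $t_0>0$. There are classical solutions of \eqref{el} with $\|\p u(0)\|_{H^{s-1}}$ arbitrarily small whose second derivatives blow up at time $t_0$.
\end{cor}

In the whole plane, shocks in bulk waves give ill-posedness for displacements in $H^{11/4}$ \cite{ACY}. With a free surface, the corollary shows that no $H^s$ norm with $s<3$ controls the classical lifespan.

\begin{rem}[Materials]
By Lemma \ref{examples}, Assumption \ref{gnl} holds for the Saint Venant-Kirchhoff model for all $\lambda,\mu$. Since $dc(0)[H_0]$ is affine in the third-order elastic constants, it fails on at most a hyperplane of these constants. It also holds for the standard harmonic material, whose pressure waves are linearly degenerate. Thus the null condition, which gives global small solutions in $\R^3$ \cite{Ag,Si}, does not prevent the breaking in Theorem \ref{main}. Viewed as plane strains, our solutions also solve the traction problem for isotropic materials in every dimension $d\geq3$.
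\end{rem}

\begin{rem}[Regularity]
The initial displacement is in $C^{2,\sigma}$, and the method requires $\sigma$ to be small. We do not prove breaking from $C^\infty$ data, and we do not prove that the singularity is stable. The construction does give $C^\infty$ solutions on $[0,T_*]$ that satisfy (a) uniformly and have arbitrarily large second derivatives at time $T_*$.
\end{rem}

\subsection{The mechanism}
We reverse time, so that the singularity is at $t=0$. A short Rayleigh wave riding on a longer one is stretched at the rate $a=\p_x[c(\nabla u)]$, and conservation of wave action makes its second derivatives decay at the rate $\frac52a$. Consider a profile spread thinly over very many dyadic frequencies, all centered on one ray. Each frequency then feels mainly the sum of the lower ones. If $Z(t,s)$ is the stretching rate due to the frequencies up to a level $s$, then approximately
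\begin{equation}\label{ric}
\p_tZ=-\frac52\int^sZ\,dZ=-\frac54Z^2,\qquad\text{with solution}\quad Z=\frac45\,\frac{s}{1+ts}.
\end{equation}
As $s\to\infty$ this is unbounded at $t=0$ and tends to $4/(5t)$ for $t>0$. The complicated kernel of the amplitude equation enters only through its limit for widely separated frequencies.

To pass to \eqref{el}, we cut the range of $s$ into intervals $[K_{m-1},K_m]$ with $K_m=K_{m-1}^2$. Each interval is realized by one pulse, placed on the exact solution built from the previous pulses. All losses in the error analysis are powers of $K_m$, and we make the new pulse shorter by a higher power of $K_m$.

Several of these ideas have precedents. Small H\"older exponents were used to simplify nonlocal equations by Elgindi and Jeong \cite{EJ} and Elgindi \cite{El}. Blow-up through a cascade of layers appears in the work of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} on the Euler equations. We use frequency envelopes in the sense of Tao \cite{Ta}. The construction of exact solutions near approximate ones goes back to Gu\`es \cite{Gu}, and the combination of time derivatives with elliptic estimates for the traction problem follows \cite{SN,WW}.

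\subsection{Organization of the paper}
Part \ref{p2} shows how to add one pulse to an exact solution with polynomial control of all constants. Its main result is Proposition \ref{add}. Part \ref{p3} concerns only the amplitude equation and justifies \eqref{ric} in Proposition \ref{cascade}. Part \ref{p4} combines the two by induction.

\begin{rem}[Notation]
The norm $\|\cdot\|$ is that of $L^2$, and $f\lesssim g$ means $f\le Cg$. Our Fourier convention is $v(X)=\int e^{iX\xi}\hat v(\xi)d\xi$. We let $\Div_*\Xi$ denote the functional $\varphi\mapsto-\int_\Omega\Xi:\nabla\varphi$ on $H^1(\Omega)$. An equation written with $\Div_*$ therefore includes the natural boundary condition.
\end{rem}

\part{Exact solutions near Rayleigh pulses}\label{p2}

Throughout this part $K\ge2$ is a parameter, and $f\preceq g$ means $f\le K^Cg$. The exponent $C$ may depend on $W$, on the number of derivatives taken, and on the constants in the hypotheses. It never depends on $K$ or on the scales $\ell,\eps,\theta$ introduced below.

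\section{A priori estimates and continuation}

By Korn's inequality, $\int_\Omega\mathsf A\nabla R:\nabla R\gtrsim\|\nabla R\|^2$ for every tensor field $\mathsf A$ uniformly close to $W''(0)$.

\begin{lem}[Energy estimate]\label{energy}
Let $\mathsf A$ be symmetric and close to $W''(0)$, and let $\p_t^2R=\Div_*(\mathsf A\nabla R+\Xi)+f$ on $[t_0,t]$. Then
\[
\|\p R(t)\|\lesssim e^{C\int_{t_0}^t\|\p_t\mathsf A\|_\infty}\Big(\|\p R(t_0)\|+\sup_{[t_0,t]}\|\Xi\|+\int_{t_0}^t(\|f\|+\|\p_t\Xi\|)\Big).
\]
\end{lem}

\begin{proof}
Apply Gronwall's inequality to
\begin{equation}\label{id}
\frac d{dt}\int\Big(\frac12|\p_tR|^2+\frac12\mathsf A\nabla R:\nabla R+\Xi:\nabla R\Big)
=\int\Big(f\cdot\p_tR+\frac12\p_t\mathsf A\nabla R:\nabla R+\p_t\Xi:\nabla R\Big).\qedhere
\end{equation}
\end{proof}

We produce compatible data at $t=0$ by applying a body force at negative times.

\begin{defn}
A \emph{forced solution} is a smooth solution of
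\[
\p_t^2U=\Div_*W'(\nabla U)+\p_x\Psi_0,\qquad U=0\text{ for }t\le-1,
\]
with $U(t)\in H^\infty(\Omega)$. Here $\Psi=(\Psi_0,\dots,\Psi_{10})\in C^\infty_c((-1,0);H^\infty(\Omega))$ satisfies $\p_t\Psi_k=\p_x\Psi_{k+1}$ for $k<10$. We set
\[
G=(\p U,\Psi),\qquad M(t)=\|\nabla G(t)\|_\infty,\qquad [\Psi]_j=\sup_t\|\nabla^j\Psi\|+\int\|\nabla^{j+1}\Psi\|\,dt.
\]
\end{defn}

We use the local existence theorem of Shibata and Nakamura \cite[Theorem 2.4]{SN}, in the half-space form recalled in \cite{WW}. For smooth compatible data with small strain and velocity it gives a unique smooth solution. The time of existence is bounded below in terms of the $H^9\times H^8$ norm of the data and finitely many norms of the force.

\begin{prop}[Tame estimate]\label{tame}
There is $\delta>0$ such that a forced solution with $\|G\|_\infty\le\delta$ satisfies
\[
\|\nabla^jG(t)\|\lesssim e^{C\int_{-1}^tM}\,[\Psi]_j,\qquad 0\le j\le8.
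\]
In particular it can be continued as long as $\|G\|_\infty\le\delta$ and $\int M<\infty$.
\end{prop}

\begin{proof}
\textbf{1. }The equations express $\p_t\p U$ and $\p_t\Psi_k$, $k<10$, through $\nabla G$. Hence a space-time derivative of order $j$ of $\p U$ is a sum of products of factors $\nabla^{a_i}G$, with $a_i\ge1$ and $\sum a_i=j$, times smooth functions of $\nabla U$. By the Gagliardo-Nirenberg inequalities, a product with at least two factors has $L^2$ norm $\lesssim\delta\|\nabla^jG\|$ if $\sum a_i=j$. Its norm is $\lesssim M\|\nabla^jG\|$ if $\sum a_i=j+1$.

\textbf{2. }Korn's inequality and elliptic regularity give $\|\nabla^{k+2}V\|\lesssim\|\nabla^kh\|+\|\nabla^{k+1}\Xi\|$ when $\Div_*(W''(0)\nabla V+\Xi)=h$. Apply this to $V=\p_t^iU$ with $k=j-1-i$, for $i=j-1,\dots,0$ in turn. By step \textbf{1} the nonlinear terms can be absorbed, and we get
\[
\|\nabla^jG\|\lesssim\|\p\p_t^jU\|+\|\nabla^j\Psi\|.
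\]

\textbf{3. }The function $R=\p_t^jU$ satisfies the equation of Lemma \ref{energy} with
\[
\mathsf A=W''(\nabla U),\qquad f=\p_x^{j+1}\Psi_j,\qquad \Xi=\p_t^jW'(\nabla U)-\mathsf A\nabla\p_t^jU.
\]
By step \textbf{1}, $\|\Xi\|\lesssim\delta\|\nabla^jG\|$ and $\|\p_t\Xi\|\lesssim M\|\nabla^jG\|$. The estimate follows from \eqref{id}, step \textbf{2} and Gronwall's inequality. The local existence theorem then gives the continuation.
\end{proof}

\section{Rayleigh modes and the amplitude equation}\label{modes}

\subsection{The modes}
On $H^1(\R_+;\mathbb C^2)$ consider the Hermitian form $\int_0^\infty W''(F)[g,\bar g]\,dY$, where $g=(i\phi,\phi')$ is the matrix with columns $i\phi$ and $\phi'$. We recall the classical facts for $F=0$ \cite[Chapter 5]{Ac}. The associated operator in $L^2$ has essential spectrum $[\mu,\infty)$ and one simple eigenvalue $c(0)^2\in(0,\mu)$. The first component of the eigenfunction does not vanish at $Y=0$.

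By perturbation theory there is, for small $F$, a simple isolated eigenvalue $c(F)^2$ with an exponentially decaying eigenfunction $\phi_F$, both smooth in $F$. We normalize by $2c\int|\phi_F|^2=1$ and set
\[
\phi(\xi,Y)=\phi_F(\xi Y),\quad\phi(-\xi,Y)=\overline{\phi(\xi,Y)}\quad(\xi>0),\qquad g(\xi,Y)=(i\xi\phi,\p_Y\phi).
\]
For real $v$ the function $\mathcal R_Fv=\int e^{iX\xi}\hat v(\xi)\phi(\xi,Y)d\xi$ is annihilated by the elliptic operator
\[
\mathcal L_F=\Div_*(W''(F)\nabla\,\cdot\,)-c(F)^2\p_X^2.
\]

For symmetric tensors $\Sigma,\Sigma_1,\Sigma_2$ define, with $g$ and its derivatives evaluated at $\xi=1$,
\[
\mathfrak c(\Sigma)=\int_0^\infty\Sigma[g,\bar g]\,dY,\qquad
\mathfrak b(\Sigma_1,\Sigma_2)=\int_0^\infty\Big(Y\Sigma_2[g,\bar g]+\frac i2\Sigma_1[\p_\xi g,\bar g]-\frac i2\Sigma_1[g,\p_\xi\bar g]\Big)dY.
\]
Both are real on real tensors. Differentiating the eigenvalue gives $dc(F)[H]=\mathfrak c(W'''(F)H)$. Finally let
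\[
b(\xi_1,\xi_2,\xi_3)=\int_0^\infty W'''(F)[g(\xi_1,Y),g(\xi_2,Y),g(\xi_3,Y)]\,dY.
\]
This kernel is symmetric. On each closed octant minus the origin it is $|\xi_1\xi_2\xi_3|$ times a smooth function homogeneous of degree $-1$. In particular
\begin{equation}\label{bb}
|b|\lesssim|\xi_1\xi_2\xi_3|/\max_i|\xi_i|.
\end{equation}

\begin{lem}\label{lowhigh}
The phase of $\phi_F$ can be chosen, smoothly in $F$, so that $dc(F)[g(\eta,0)]=i\kappa\eta$ with $\kappa=\kappa(F)>0$. Then for $\xi>0$, $|\eta|\le\xi/2$ and $\pm=\sgn\eta$,
\begin{equation}\label{exp}
b(\eta,\xi-\eta,-\xi)=i\kappa\eta\big(\xi-\tfrac\eta2\big)+\nu_\pm\eta^2+O(|\eta|^3/\xi).
\end{equation}
Here $\nu_\pm\eta^2=\mathfrak b\big(i\eta W'''g(\eta,0),W'''\p_Yg(\eta,0)\big)$ and $\nu_-=\overline{\nu_+}$. The remainder obeys the same bound after application of $\xi\p_\xi$. When $F=0$, the numbers $\nu_\pm$ are purely imaginary.
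\end{lem}

\begin{proof}
The map $\phi\mapsto\mathsf P\bar\phi$ intertwines the forms for $F$ and $\mathsf PF\mathsf P$. So $c(\mathsf PF\mathsf P)=c(F)$, and $dc(0)$ vanishes on off-diagonal matrices. For $F=0$ we may take the components $\phi^1$ real and $\phi^2$ imaginary. Then $g$ has imaginary diagonal and real off-diagonal entries. By the boundary condition, the diagonal part of $g(1,0)$ is $i\phi^1(0)H_0$. Hence
\[
dc(0)[g(1,0)]=i\phi^1(0)\,dc(0)[H_0]\ne0.
\]
This gives the first claim, and at $F=0$ the required change of phase is at most a sign.

For \eqref{exp}, insert into $b$ the expansions
\[
g(\eta,Y)=g(\eta,0)+Y\p_Yg(\eta,0)+O(|\eta|^3Y^2),\qquad g(\xi-\eta,Y)=g(\xi,Y)-\eta\,\p_\xi g(\xi,Y)+\cdots,
\]
and use $\int\Sigma[g,\bar g](\xi,Y)\,dY=\xi\,\mathfrak c(\Sigma)$.

By reflection symmetry, each term of $W'''(0)[\cdot,\cdot,\cdot]$ contains an even number of off-diagonal entries, hence an odd number of diagonal ones. So $b$ is purely imaginary when $F=0$, and so is $\nu_\pm$.
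\end{proof}

We write $\kappa_0=\kappa(0)$. The next lemma checks Assumption \ref{gnl} in two standard cases.

\begin{lem}\label{examples}
Let $W=\frac\lambda2(\tr E)^2+\mu|E|^2$ and $C_H=(I+H)^T(I+H)$. Assumption \ref{gnl} holds for $E=\frac12(C_H-I)$ (Saint Venant-Kirchhoff) and for $E=C_H^{1/2}-I$ (harmonic).
\end{lem}

\begin{proof}
Let $k=\lambda/(\lambda+2\mu)\in(-1,1)$ and $S(H)=W''(0)H$, so that $S(H_0)=\operatorname{diag}(2\mu(1+k),0)$. In the first case
\[
W'''(0)[H_0,g,\bar g]=S(H_0):g^T\bar g+2\re S(g):H_0\bar g.
\]
Testing the eigenvalue equation with $H_0\phi$ gives
\[
dc(0)[H_0]=\int_0^\infty\Big(2\mu(1+k)|\phi|^2+2c^2\big(|\phi^1|^2-k|\phi^2|^2\big)\Big)dY,
\]
which is positive because $c^2<\mu$. In the second case the cubic part of $W$ is $\frac{\lambda+\mu}4\tr H\,(H_{21}-H_{12})^2$. Hence $dc(0)[H_0]=\frac{\lambda+\mu}2(1-k)\int|g_{21}-g_{12}|^2$, which is positive because a Rayleigh wave is not curl free.
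\end{proof}

\subsection{The amplitude equation on a background}
Let $U$ be a forced solution and let $\gamma$ be its Rayleigh ray with $\gamma(0)=0$. Let $F(t),\Sigma_1(t),\Sigma_2(t)$ be the values at $(t,\gamma(t),0)$ of $\nabla U$, $\p_xW''(\nabla U)$, $\p_yW''(\nabla U)$. Write $c=c(F(t))$. For a real profile $v(t,X)$ put $w=\mathcal R_{F(t)}v$ and
\begin{equation}\label{Xi}
\Xi=(X\Sigma_1+Y\Sigma_2)\nabla w+\tfrac12W'''(F)[\nabla w,\nabla w]+(2c\,\p_tw+\dot c\,w)\otimes e_1.
\end{equation}
This stress will be the source for the corrector. The solvability condition is
\begin{equation}\label{solv}
\int_0^\infty\hat\Xi(\xi,Y):\overline{g(\xi,Y)}\,dY=0\quad\text{for }\xi\ne0.
\end{equation}
We compute it using $\widehat{Xf}=i\p_\xi\hat f$ and the normalization of $\phi_F$. For $\xi>0$ it reads
\begin{equation}\label{amp}
\p_t\hat v=a\big(\xi\p_\xi+\tfrac12\big)\hat v-i\beta\hat v-\frac i2\int b(\eta,\xi-\eta,-\xi)\hat v(\eta)\hat v(\xi-\eta)\,d\eta,
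\end{equation}
with real coefficients
\begin{equation}\label{ab}
a=\mathfrak c(\Sigma_1)=\p_x[c(\nabla U)](t,\gamma,0),\qquad\beta=\mathfrak b(\Sigma_1,\Sigma_2)+2c\im\int_0^\infty\p_t\phi_{F(t)}\cdot\overline{\phi_{F(t)}}\,dY.
\end{equation}
For $\xi<0$ one takes complex conjugates. When $U=0$ this is the usual amplitude equation. The \emph{center} $X_0(t)$ of a profile is defined by
\begin{equation}\label{center}
\dot X_0=aX_0+\kappa\,\p_Xv(t,X_0),\qquad X_0(0)=0.
\end{equation}

\begin{lem}\label{profile}
Let $\hat v(0)\in C_c^\infty(\R\setminus0)$. Equation \eqref{amp} has a unique local solution for which all $(X\p_X)^k\p_X^jv$ are continuous in $\dot H^{-1/2}$. It can be continued as long as $\mathfrak m=|a|+\|\xi^2\hat v\|_{L^1}$ is integrable in time. If $T\le1$, $\int_0^T\mathfrak m\lesssim\log K$, and these norms are $\preceq1$ at $t=0$, then they are $\preceq1$ on $[0,T]$.
\end{lem}

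\begin{proof}
We give the a priori estimates. Existence follows from them by the usual frequency truncation, as in \cite{Hu,CW}. Let $\mathcal B(v,v)$ be the quadratic term in \eqref{amp}, let $q\ge\frac12$, and put $\psi_q(\xi)=\sgn\xi\,|\xi|^{2q}$. The linear terms contribute $O(|a|)$ to the growth rate of each homogeneous Sobolev norm.

\textbf{1. }On $\xi_1+\xi_2+\xi_3=0$, the bound \eqref{bb} gives $|b\sum_i\psi_q(\xi_i)|\lesssim\min|\xi_i|^2\max|\xi_i|^{2q}$. Symmetrizing and using Young's inequality, we get $\frac d{dt}\|v\|_{\dot H^q}\lesssim\mathfrak m\|v\|_{\dot H^q}$.

\textbf{2. }Separating the cases $|\xi_1|\le|\xi_2|/2$ and $|\xi_1|>|\xi_2|/2$, we also have
\[
|b|\,|\psi_q(\xi_2)+\psi_q(\xi_3)|\lesssim\xi_1^2|\xi_2\xi_3|^q+|\xi_1|^{q+3/2}\big(|\xi_2|^{1/2}|\xi_3|^q+|\xi_2|^q|\xi_3|^{1/2}\big).
\]
So a solution $z$ of the linearization of \eqref{amp} with source $h$ satisfies
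\[
\frac d{dt}\|z\|_{\dot H^q}\lesssim\mathfrak m\|z\|_{\dot H^q}+\||\xi|^{q+3/2}\hat v\|_{L^1}\|z\|_{\dot H^{1/2}}+\|h\|_{\dot H^q}.
\]
For $q=\frac12$ the middle term is bounded by the first, and this case also gives uniqueness. By homogeneity of $b$, the function $z=(X\p_X)^kv$ solves the linearized equation with $h$ a combination of terms $\mathcal B((X\p_X)^iv,(X\p_X)^jv)$, $i,j<k$. We argue by induction on $k$, treating $q=\frac12$ first.

\textbf{3. }The $\dot H^{-1/2}$ bounds follow from the equation, since \eqref{bb} gives $\|\mathcal B(z_1,z_2)\|_{\dot H^{-1/2}}\lesssim\|\xi\hat z_1\|_{L^1}\|z_2\|_{\dot H^{1/2}}$.
\end{proof}

\section{Adding a pulse to an exact solution}

\begin{ass}\label{back}
Let $T,\ell\in(0,1]$. The forced solution $U$ is defined for $t\le T$ and satisfies
\[
\|G\|_\infty\le\delta/2,\qquad M\preceq1,\qquad\int_{-1}^TM\lesssim\log K,\qquad[\Psi]_j\preceq\ell^{2-j}\quad(2\le j\le5).
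\]
The profile $v$ solves \eqref{amp} on $[0,T]$ with $\int_0^T\|\xi^2\hat v\|_{L^1}\lesssim\log K$. The function $\hat v(0)$ is supported in $K^{-C}\le|\xi|\le K^C$, and each of its derivatives is $\preceq1$.
\end{ass}

The second derivatives of a linear Rayleigh wave at a boundary point are determined by one complex number. Namely, there is a complex tensor $\mathsf H_F$, smooth in $F$, such that
\begin{equation}\label{H}
\nabla\p\big[(\mathcal R_Fv)(x-c(F)t,y)\big]_{t=x=y=0}=\re(I\,\mathsf H_F),\qquad I=-2\kappa_0\int_0^\infty\xi^2\hat v\,d\xi.
\end{equation}
Note that $\re I=\kappa_0v''(0)$. For a solution of \eqref{amp}, let $I(t)$ be this number for the centered profile $v(t,\cdot+X_0(t))$.

\begin{prop}\label{add}
Under Assumption \ref{back} there is $n_0$, independent of $K$ and $\ell$, with the following property. Let $0<\theta\le K^{-n_0}$ and $\eps=\theta\ell$. Then there is a forced solution $U^+$ on $t\le T$, equal to $U$ for $t\le-\eps$. Its force is $\Psi+\Psi'$, where $\Psi'$ is supported in $-\eps<t<0$ and
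\[
\|\nabla^j\Psi'\|\preceq\eps^{2-j},\qquad\|\nabla^j\Psi'\|_\infty\preceq\eps^{1-j}.
\]

(a) On $[0,T]$ we have
\[
U^+=U+\eps^2w\Big(t,\frac{x-\gamma(t)}\eps,\frac y\eps\Big)+R,
\]
where
\begin{equation}\label{R}
\|\p R\|\preceq\eps^2\theta^{1/2},\qquad\|\nabla^3\p R\|\preceq\eps^{-1},\qquad\eps^{-1}\|\p R\|_\infty+\|\nabla\p R\|_\infty+\|\nabla^2\p R\|\preceq\theta^{1/6}.
\end{equation}
On $[-\eps,0]$ the same holds with the pulse replaced by the function $D_0$ in \eqref{D0}.

(b) The Rayleigh ray $\gamma^+$ of $U^+$ with $\gamma^+(0)=0$ satisfies, on $[0,T]$, $|\gamma^+-\gamma|\preceq\eps$ and
\[
\big|\nabla\p U^+(t,\gamma^+,0)-\nabla\p U(t,\gamma,0)-\re(I(t)\mathsf H_{F(t)})\big|\preceq\theta^{1/6}.
\]
\end{prop}

\begin{proof}
We use the variables $X=(x-\gamma(t))/\eps$, $Y=y/\eps$ and $r=|(X,Y)|$. Derivatives and norms of $w,w_1,\Xi,\Theta$ are taken in these variables. Note that $\eps\le\theta$.

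\textbf{1. The leading term. }Proposition \ref{tame} gives $\|\nabla^jG\|\preceq\ell^{2-j}$ for $2\le j\le5$. By $\|f\|_\infty^2\lesssim\|f\|\|\nabla^2f\|$ and step \textbf{1} of its proof,
\begin{equation}\label{U}
\|\p^{k+1}U\|_\infty\preceq\ell^{1-k},\qquad k=1,2,3.
\end{equation}
Thus the derivatives of order $i\le2$ of $a,\beta,\dot F,\Sigma_1,\Sigma_2$ are $\preceq\ell^{-i}$.

The Fourier transform in $X$ of $X^iY^{k-i}\nabla^{k+j}w$ is a sum of terms $|\xi|^j(\xi\p_\xi)^l\hat v(\xi)\,\tilde\phi_\pm(|\xi|Y)$ with $\tilde\phi_\pm$ exponentially decaying. So Lemma \ref{profile} and equation \eqref{amp} give, for all $k,j\ge0$,
\begin{equation}\label{w}
\|r^k\nabla^{k+j}w\|\preceq1,\qquad\|r^k\nabla^{k+j}\p_t^iw\|\preceq\ell^{1-i}\quad(1\le i\le3).
\end{equation}
Consequently $\|r^k\nabla^{k+j}\p_t^i\Xi\|\preceq\ell^{-i}$ for $i\le2$.

\textbf{2. The corrector. }Let $J$ be a smooth Fourier multiplier in $X$, equal to $0$ for $|\xi|\le\theta^{1/2}$ and to $1$ for $|\xi|\ge2\theta^{1/2}$. We solve
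\begin{equation}\label{w1}
\mathcal L_Fw_1=-\Div_*J\Xi.
\end{equation}
At $\xi=\pm1$ the form of $\mathcal L_F$ on $H^1(\R_+)$ is Fredholm, with kernel spanned by $\phi(\pm1,\cdot)$. Invert it on the orthogonal complement of the kernel, and extend to all $\xi$ by scaling. This defines an operator $J\Xi\mapsto\nabla w_1$ that is bounded on $L^2$, smooth in $F$, and commutes with translations in $X$ and with dilations. By \eqref{solv} it solves \eqref{w1}. Recovering normal derivatives from the equation, we obtain
\begin{equation}\label{w1b}
\|\nabla^{1+j}\p_t^iw_1\|\preceq\ell^{-i},\qquad\|\p_t^iw_1\|\preceq\theta^{-1/2}\ell^{-i}\quad(i\le2),\qquad\|r\nabla^2w_1\|\preceq\theta^{-1/2}.
\end{equation}
For the last bound, ellipticity gives the pointwise inequality
\[
r|\nabla^2w_1|\lesssim|(X\p_X+Y\p_Y)\nabla w_1|+r|\nabla J\Xi|.
\]
The first term is controlled by commuting with dilations, and $[X,J]$ has norm $O(\theta^{-1/2})$.

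\textbf{3. The residual for $t\ge0$. }Let $D=\eps^2w+\eps^3w_1$, and write $W''(\nabla U)=W''(F)+\eps\Sigma^\eps$. Since $\dot\gamma=c$, the terms of order $1$ and $\eps$ cancel by $\mathcal L_Fw=0$ and \eqref{w1}. What remains is
\[
\p_t^2D-\Div_*\big(W'(\nabla U+\nabla D)-W'(\nabla U)\big)=f-\Div_*(\eps^2\Theta),
\]
where
\begin{align*}
f&=\eps^2(\p_t^2w-2c\,\p_t\p_Xw_1-\dot c\,\p_Xw_1)+\eps^3\p_t^2w_1,\\
\Theta&=(1-J)\Xi+(\Sigma^\eps-X\Sigma_1-Y\Sigma_2)\nabla w+\eps\Sigma^\eps\nabla w_1+\eps\Theta'.
\end{align*}
Here $\Theta'$ collects the other Taylor terms. Each of them is at least quadratic in $(\nabla w,\nabla w_1)$, and its coefficient is either bounded or, for a term $\nabla w\nabla w$, of size $\preceq r$.

At fixed $(x,y)$, the operator $\eps\p_t$ becomes $\mathcal D=\eps\p_t-c\,\p_X$. By \eqref{U},
\begin{gather*}
|\Sigma^\eps|\preceq\min(r,\eps^{-1}),\qquad|\mathcal D\Sigma^\eps|\preceq1,\\
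|\Sigma^\eps-X\Sigma_1-Y\Sigma_2|\preceq\min(r,\theta r^2),\qquad|\mathcal D(\Sigma^\eps-X\Sigma_1-Y\Sigma_2)|\preceq\theta r.
\end{gather*}
Also $\|\p_X(1-J)\Xi\|\lesssim\theta^{1/2}\|\Xi\|$. With \eqref{w} and \eqref{w1b} this gives $\|\Theta\|\preceq1$ and $\|\mathcal D\Theta\|\preceq\theta^{1/2}$. In the original variables,
\begin{equation}\label{res}
\|f\|+\|\eps^2\Theta\|+\|\p_t(\eps^2\Theta)\|\preceq\eps^2\theta^{1/2}.
\end{equation}

\textbf{4. Switching on the pulse. }Let $\chi_1$ be smooth, equal to $0$ near $(-\infty,-1]$ and to $1$ on $[-\frac12,\infty)$. For $t\le0$ set
\begin{equation}\label{D0}
D_0=\chi_1(t/\eps)\,\eps^2w\Big(0,\frac{x-c(F(0))t}\eps,\frac y\eps\Big),\qquad f'=\p_t^2D_0-\Div_*\big(W''(F(0))\nabla D_0\big).
\end{equation}
The functional $f'$ has no boundary part. It is a smooth function supported in $-\eps<t\le-\eps/2$. Put $\Psi'_k=\p_x^{-k-1}\p_t^kf'$. The stated bounds on $\Psi'$ follow from the hypothesis on $\hat v(0)$.

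Let $U^+$ be the local solution with force $\Psi+\Psi'$. On $[-\eps,0]$ the approximate solution $U+D_0$ leaves the residual stress
\[
W'(\nabla U+\nabla D_0)-W'(\nabla U)-W''(F(0))\nabla D_0.
\]
Its $L^2$ norm is $\preceq\eps^3$ and that of its time derivative is $\preceq\eps^2$, because $|\nabla U-F(0)|\preceq\eps(1+r)$ there. Moreover $\|\p(D-D_0)(0)\|\preceq\eps^3$.

\textbf{5. Continuous induction. }Suppose that $\|\p R\|_\infty\le\eps$ and $\|\nabla\p R\|_\infty\le1$ up to some time. For $t\geq0$ we have
\begin{equation}\label{sup}
\|\nabla\p(\eps^2w)\|_{L^\infty_{x,y}}\le C\|\xi^2\hat v\|_{L^1}+\eps K^C.
\end{equation}
Hence, for large $n_0$, the solution $U^+$ satisfies $\|G^+\|_\infty\le\delta$ and $\int M^+\lesssim\log K$. Proposition \ref{tame} gives $\|\nabla^3\p U^+\|\preceq\eps^{-1}$, and the second bound in \eqref{R} follows.

Apply Lemma \ref{energy} to $U^+-U-D_0$ on $[-\eps,0]$, and then to $U^+-U-D$ for $t\ge0$. The tensor $\mathsf A$ is the mean of $W''$ between the exact and approximate gradients, so $\int\|\p_t\mathsf A\|_\infty\lesssim\log K$. Step \textbf{4}, \eqref{res} and $\|\p(\eps^3w_1)\|_{L^2_{x,y}}\preceq\eps^3$ give the first bound in \eqref{R}. The third follows from the first two by interpolation in two dimensions.

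For large $n_0$ this improves the assumed bounds, also across $t=0$. By Proposition \ref{tame}, $U^+$ exists up to time $T$. This proves (a).

\textbf{6. The new ray. }By \eqref{center} we have $|X_0|\preceq1$, and by Lemma \ref{lowhigh} we have $dc(F)[\nabla w(t,X,0)]=\kappa\,\p_Xv$. Let $\tilde\gamma=\gamma+\eps X_0$. Taylor expansion, \eqref{U} and \eqref{R} give
\[
\big|c(\nabla U^+(t,\tilde\gamma,0))-c-\eps aX_0-\eps\kappa\,\p_Xv(t,X_0)\big|\preceq\eps\theta^{1/6}.
\]
So $\tilde\gamma$ solves the equation of $\gamma^+$ with this error, and Gronwall's inequality yields $|\gamma^+-\tilde\gamma|\preceq\eps\theta^{1/6}$. Now evaluate $\nabla\p$ of the three terms of $U^+$ at $(t,\gamma^+,0)$, using \eqref{U}, \eqref{w}, \eqref{H} and \eqref{R}. This proves (b).
\end{proof}

\part{A cascade for the amplitude equation}\label{p3}

\section{The profiles}

Let $\alpha>0$ be small, $K_0\ge1/\alpha$, and $K_m=K_0^{2^m}$. Put $A(t,s)=s/(1+ts)$, so that $\p_tA=-A^2$. Fix a smooth even function $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. For $m\ge1$ and $\xi>0$ set
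\[
s_m(\xi)=K_{m-1}+(K_m-K_{m-1})\frac{\xi^\alpha}{1+\xi^\alpha}.
\]
The $m$th profile $v_m$ solves an equation \eqref{amp}, whose coefficients $a,\beta,F$ may depend on $m$. Its data are given for $\xi>0$ by
\begin{equation}\label{data}
-2\kappa_0\xi^2\hat v_m(0,\xi)=\tfrac45s_m'(\xi)\big(\chi(\xi/\Lambda_m)-\chi(\Lambda_m\xi)\big),\qquad\Lambda_m=8K_m^{2/\alpha}.
\end{equation}

In this part $\hat v_m$ denotes the transform of the \emph{centered} profile $v_m(t,\cdot+X_0(t))$. For $0<\zeta\le\infty$ let
\[
I_m(t,\zeta)=-2\kappa_0\int_0^\infty\chi(\xi/\zeta)\,\xi^2\hat v_m(t,\xi)\,d\xi.
\]
We join these into one complex function of $s\ge K_0$ by
\[
Z(t,K_0)=\tfrac45A(t,K_0),\qquad Z(t,s_m(\zeta))=Z(t,K_{m-1})+I_m(t,\zeta).
\]
Its real part is the stretching rate in \eqref{ric}. Its imaginary part measures the asymmetry of the profiles. Finally let
\begin{equation}\label{Gm}
\cG_m(t)=\int_{K_{m-1}}^{K_m}(1+ts)^{-3/2}ds,\qquad\text{so that}\quad\sum_{k\le m}\cG_k\le2A(t,K_m),\quad\cG_m\le2t^{-3/2}K_m^{-1/4}.
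\end{equation}

\begin{prop}\label{cascade}
There are $\alpha_0,C>0$, depending only on $W$, such that the following holds for $\alpha\le\alpha_0$ and $T\le1$. Suppose $v_1,\dots,v_{m-1}$ have been obtained from this proposition. Suppose that on $[0,T]$ the coefficients of the $m$th equation satisfy
\begin{equation}\label{coef}
|F|\le\alpha,\qquad|a-\re Z_-|\le\alpha A_-,\qquad|\beta|\le\frac{|\nu_+(0)|}{\kappa_0}|\im Z_-|+\alpha A_-,
\end{equation}
where $Z_-=Z(t,K_{m-1})$ and $A_-=A(t,K_{m-1})$. Then $v_m$ exists on $[0,T]$, and
\begin{gather}
\|\xi^2\hat v_m\|_{L^1}+\|v_m\|_{\dot H^{5/2}}\le C\cG_m(t),\label{size}\\
\big|Z(t,s)-\tfrac45A(t,s)\big|\le\tfrac1{100}A(t,s)\quad\text{for }K_0\le s\le K_m.\label{Zb}
\end{gather}
\end{prop}

\section{Proof of Proposition \ref{cascade}}

We drop the index $m$. We regard $s=s_m(\xi)$, $\tau=ts$, $A=A(t,s)$ and $Z$ as functions of $\xi$, and we set
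\[
E(t,\xi)=\xi s'(\xi)(1+\tau)^{-3/2},\qquad\cG(t,\xi)=\int_0^\xi E(t,\eta)\frac{d\eta}\eta=\int_{K_{m-1}}^{s(\xi)}(1+ts')^{-3/2}ds'.
\]
The functions $E$, $A$ and $1+\tau$ are \emph{slowly varying}: $\xi\p_\xi$ of their logarithms is $O(\alpha)$. Since $\xi s'\le\alpha s$,
\begin{equation}\label{E}
E\le\alpha A(1+\tau)^{-1/2},\qquad E\lesssim\alpha\cG,\qquad\cG\le2A,\qquad\p_t\log E=-\tfrac32A.
\end{equation}
We write $\|\cdot\|_\xi$ for the $L^2$ norm over frequencies comparable to $\xi$.

\begin{proof}[Proof of Proposition \ref{cascade}]
\textbf{1. The induction assumptions. }For $\zeta>0$ let $\omega_\zeta(\xi)=(\xi/\zeta+\zeta/\xi)^{-1/10}$ and
\[
N_\zeta=\|\omega_\zeta\xi^{5/2}\hat v\|_{L^2(\R_+)},\qquad N'_\zeta=\|\omega_\zeta\xi^{7/2}\p_\xi\hat v\|_{L^2(\R_+)}.
\]
By \eqref{data} both are at most $C_0E(0,\zeta)$ at $t=0$, where $C_0$ depends only on $W$. Let
\[
\Delta=Z-\tfrac45A,\qquad B(t,s)=\tfrac1{100}\,e^{-L(1+ts)^{-1/4}}A(t,s).
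\]
We choose constants $P$ and $L$ below, depending only on $W$, and then $\alpha$. Assume that up to some time
\begin{equation}\label{boot}
N_\zeta\le2C_0E(t,\zeta),\qquad N'_\zeta\le2C_0\big(E(1+\tau)^P\big)(t,\zeta),\qquad|\Delta|\le B,
\end{equation}
for all $\zeta>0$ and all $s\le K_m$. We will improve each bound by a factor $2$. For $s\le K_{m-1}$ this has been done at the earlier stages.

The suprema of the corresponding ratios are continuous in time, by Lemma \ref{profile} and because $\alpha<\frac1{10}$. At $t=0$ the cutoffs in \eqref{data} remove at most $2/K_m$ from $I_m$, so $|\Delta(0,s)|\lesssim\alpha s$. Hence $|\Delta(0,s)|\le\frac12B(0,s)$ for small $\alpha$.

By \eqref{boot},
\begin{equation}\label{dy}
\int_\xi^{2\xi}\eta^2|\hat v|\,d\eta\lesssim\|\eta^{5/2}\hat v\|_\xi\lesssim E(\xi),\qquad\int_0^\xi\eta^2|\hat v|\,d\eta\lesssim\cG(\xi).
\end{equation}
This implies \eqref{size} and the continuation criterion of Lemma \ref{profile}, and $|\Delta|\le B$ implies \eqref{Zb}. So it suffices to improve \eqref{boot}.

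\textbf{2. Separating the low frequencies. }Centering adds the term $i\xi\kappa\,\p_Xv(0)\hat v=-\kappa\xi\hat v(\xi)\int\eta\hat v\,d\eta$ to \eqref{amp}. By \eqref{exp} and the symmetry of $b$, for $\xi>0$,
\begin{equation}\label{para}
\p_t\hat v=a\big(\xi\p_\xi+\tfrac12\big)\hat v-i\beta\hat v+\mathcal P\hat v+\mathcal E,
\end{equation}
where
\[
\mathcal P\psi(\xi)=\int\chi(\eta/\xi)\hat v(\eta)\big\{k(\xi,\eta)\psi(\xi-\eta)-\kappa\eta\xi\psi(\xi)\big\}d\eta,\qquad k=\kappa\eta\big(\xi-\tfrac\eta2\big)-i\nu_\pm\eta^2.
\]
The error $\mathcal E$ has three parts.
\begin{itemize}
\item The remainder in \eqref{exp}. The frequencies $|\eta|\sim2^{-j}\xi$ contribute $\lesssim2^{-j}E(2^{-j}\xi)E(\xi)$ to $\|\xi^{5/2}\mathcal E\|_\xi$.
\item The interactions with $|\eta|,|\xi-\eta|\gtrsim\xi$. By \eqref{bb} and the Cauchy-Schwarz inequality, those at frequency $2^j\xi$ contribute $\lesssim2^{-4j}E(2^j\xi)^2$.
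\item The term $-\kappa\xi\hat v(\xi)\int(1-\chi(\eta/\xi))\eta\hat v\,d\eta$. The frequencies $|\eta|\sim2^j\xi$ contribute $\lesssim2^{-j}E(2^j\xi)E(\xi)$.
\end{itemize}
The kernels satisfy the same bounds after application of $\xi\p_\xi$. Since $E$ and $1+\tau$ vary slowly, summing over $j$ gives
\begin{equation}\label{err}
\|\xi^{5/2}\mathcal E\|_\xi\lesssim E^2,\qquad\|\xi^{7/2}\p_\xi\mathcal E\|_\xi\lesssim E^2(1+\tau)^P.
\end{equation}

\textbf{3. Two identities. }Let $\rho=\omega_\zeta\xi^q$ with $q=\frac52$ or $\frac72$. Put $p=\xi\rho'/\rho\in[q-\frac1{10},q+\frac1{10}]$ and $h=\rho\psi$. Integration by parts gives
\begin{equation}\label{i1}
\re\big\langle\rho(\xi\p_\xi+\tfrac12)\psi,h\big\rangle=-\int p|h|^2.
\end{equation}
The last term of $\mathcal P$ multiplies $\psi$ by an imaginary function, because $v$ is real. For the other term we use $\overline{k(\xi-\eta,-\eta)}=-k(\xi,\eta)$, and we symmetrize under $(\xi,\eta)\mapsto(\xi-\eta,-\eta)$. Since $\rho(\xi)/\rho(\xi-\eta)=1+p\eta/\xi+O(\eta^2/\xi^2)$, we find
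\begin{equation}\label{i2}
\re\langle\rho\mathcal P\psi,h\rangle=\re\iint_{|\eta|\le\xi/2}\Big(\kappa p(\xi)\chi(\eta/\xi)\eta^2+O(|\eta|^3/\xi)\Big)\hat v(\eta)h(\xi-\eta)\overline{h(\xi)}\,d\eta\,d\xi.
\end{equation}
We will also use that a product $f$ of powers of $E$, $A$ and $1+\tau$ satisfies, for small $\alpha$,
\begin{equation}\label{slow}
\int\omega_\zeta^2f\,\frac{d\xi}\xi\lesssim f(\zeta),\qquad\int\omega_\zeta^2f\,|A-A(\zeta)|\,\frac{d\xi}\xi\lesssim\alpha(Af)(\zeta).
\end{equation}

\textbf{4. The estimate of $N'_\zeta$. }Differentiate \eqref{para} and put $\psi=\p_\xi\hat v$. We obtain
\[
\p_t\psi=a\big(\xi\p_\xi+\tfrac32\big)\psi-i\beta\psi+\mathcal P\psi+\kappa\int\chi(\eta/\xi)\eta\hat v(\eta)\big(\hat v(\xi-\eta)-\hat v(\xi)\big)d\eta+\mathcal E'.
\]
Here $\mathcal E'$ consists of $\p_\xi\mathcal E$ and the terms in which $\chi$ is differentiated. It obeys the second bound in \eqref{err}. By \eqref{dy} the integral has local norm $\lesssim\cG\|\psi\|_\xi$. We also have $|a|\lesssim A_-\le A$. Now \eqref{i1}, \eqref{i2}, \eqref{E} and \eqref{slow} give
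\[
\frac12\frac d{dt}(N'_\zeta)^2\le C_1A(N'_\zeta)^2+C\alpha AE^2(1+\tau)^{2P},
\]
with the functions on the right evaluated at $\zeta$. The constant $C_1$ comes from \eqref{dy} and the bound on $a$, so it does not depend on $P$.

Choose $P=C_1+2$. Since $\p_t\log(1+\tau)=A$, the ratio $z=(N'_\zeta)^2E^{-2}(1+\tau)^{-2P}$ satisfies $\dot z\le A(-z+C\alpha)$. Thus $z\le C_0^2$ for small $\alpha$.

\textbf{5. The estimate of $N_\zeta$. }This step needs the exact rate of decay. Take $q=\frac52$ and $\psi=\hat v$ in step \textbf{3}. In the main term of \eqref{i2} we replace $h(\xi-\eta)$ by $h(\xi)$. By \eqref{boot},
\[
\|h(\cdot-\eta)-h\|_\xi\lesssim\omega_\zeta E\,\min\big(1,(1+\tau)^P|\eta|/\xi\big).
\]
The error this produces on the frequencies comparable to $\xi$ is therefore bounded by a constant times
\[
\omega_\zeta^2E^2\sum_{j\ge0}E(2^{-j}\xi)\min\big(1,2^{-j}(1+\tau)^P\big)\lesssim\omega_\zeta^2E^3(1+\tau)^{CP\alpha}\log(2+\tau)\lesssim\alpha A\,\omega_\zeta^2E^2.
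\]
The last inequality uses the factor $(1+\tau)^{-1/2}$ in \eqref{E}. The $O(|\eta|^3/\xi)$ term in \eqref{i2} and the term $\mathcal E$ produce errors of the same size.

Next, $\kappa\int\chi(\eta/\xi)\eta^2\hat v\,d\eta=-(\kappa/\kappa_0)\re I_m(t,\xi)$. By \eqref{coef} and \eqref{boot},
\[
a+(\kappa/\kappa_0)\re I_m=\re Z+O(\alpha A)\ge0.78A.
\]
As $p\ge2.4$, we conclude from \eqref{i1}, \eqref{i2} and \eqref{slow} that
\[
\frac12\frac d{dt}N_\zeta^2\le-1.8\,AN_\zeta^2+C\alpha AE^2,
\]
again with $A,E$ evaluated at $\zeta$. By \eqref{E}, $z=N_\zeta^2/E^2$ satisfies $\dot z\le A(-0.6z+C\alpha)$. Thus $z\le C_0^2$ for small $\alpha$.

\textbf{6. The Riccati equation. }Integrate \eqref{para} against $\varphi(\xi)=\chi(\xi/\zeta)\xi^2$. The dilation term gives $-a\int(\xi\varphi'+\frac12\varphi)\hat v$. In the first term of $\mathcal P$, substitute $\xi\to\xi+\eta$ and expand in $\eta/\xi$. The terms of order $\eta\xi$ cancel, and
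\[
\int\varphi\,\mathcal P\hat v=\iint\chi(\eta/\xi)\,\eta^2\hat v(\eta)\,\hat v(\xi)\Big(\kappa\big(\xi\varphi'+\tfrac12\varphi\big)-i\nu_\pm\varphi\Big)d\eta\,d\xi+O\Big(\int_0^\zeta E^2\frac{d\xi}\xi\Big).
\]
The error here is $O(\alpha A\cG)$ at $\zeta$, and so is the contribution of $\mathcal E$. We have $\xi\varphi'+\frac12\varphi=\frac52\varphi$ except where $\xi\sim\zeta$, and that region contributes $O(AE)=O(\alpha A\cG)$.

Let $I_*(\xi)=-2\kappa_0\int_0^\xi\eta^2\hat v\,d\eta$, which differs from $I_m(t,\xi)$ by $O(E)$. We have shown that
\begin{gather*}
\p_tI_m(t,\zeta)=-\int_0^\infty\chi(\xi/\zeta)\,\Gamma(\xi)\,dI_*(\xi)+O(\alpha A\cG),\\
\Gamma=\frac52\Big(a+\frac\kappa{\kappa_0}\re I_m\Big)+i\Big(\beta-\frac{\re(\nu_+I_m)}{\kappa_0}\Big).
\end{gather*}
Put $\Delta^*(t,s)=\sup_{K_0\le s'\le s}|\Delta(t,s')|$. Then $|\im Z|$, $|\im Z_-|$ and $\frac12|\im I_m|$ are at most $\Delta^*$. By Lemma \ref{lowhigh}, $\re\nu_+=O(\alpha)$. So \eqref{coef} gives
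\[
\Gamma=\tfrac52(Z_-+I_*)+O(\Delta^*+\alpha A).
\]
The main term integrates exactly. For the error we use \eqref{dy} and the monotonicity of $\Delta^*$ in $s$. We get, for $K_{m-1}\le s\le K_m$,
\[
\Big|\p_t(Z-Z_-)+\frac54(Z^2-Z_-^2)\Big|\lesssim\int_{K_{m-1}}^s\Delta^*(t,s')(1+ts')^{-3/2}ds'+\alpha A\cG.
\]
Add the corresponding inequalities of the earlier stages, taken at $s=K_1,\dots,K_{m-1}$. The function $Z(t,K_0)$ solves $\p_tZ=-\frac54Z^2$ exactly, so the left sides telescope. With \eqref{Gm} we obtain
\begin{equation}\label{ricc}
\Big|\p_tZ+\frac54Z^2\Big|\le C_2\int_{K_0}^s\Delta^*(t,s')(1+ts')^{-3/2}ds'+C_2\alpha A^2.
\end{equation}
The constant $C_2$ does not depend on $m$, $L$ or $\alpha$.

\textbf{7. The estimate of $\Delta$. }We have $\p_tZ+\frac54Z^2=\p_t\Delta+2A\Delta+\frac54\Delta^2$. Also $\Delta^*\le B$, because $B$ increases with $s$. So \eqref{ricc} implies
\[
\big(\p_t+\tfrac32A\big)|\Delta|\le C_2\int_0^sB(t,s')(1+ts')^{-3/2}ds'+C_2\alpha A^2.
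\]
On the other hand,
\[
\big(\p_t+\tfrac32A\big)B=\Big(\frac12+\frac L4(1+\tau)^{-1/4}\Big)AB.
\]
The integral above is always at most $2AB$. For $\tau\ge1$ it is at most $8AB/L$, since then $1/t\le2A$ and
\[
\int_0^se^{-L(1+ts')^{-1/4}}(1+ts')^{-5/4}ds'\le\frac4{Lt}\,e^{-L(1+\tau)^{-1/4}}.
\]
Choose $L=64C_2$, and then $\alpha$ so small that $C_2\alpha\le e^{-L}/800$. In both cases $\tau\le1$ and $\tau\ge1$ we get
\[
\big(\p_t+\tfrac32A\big)|\Delta|\le\tfrac12\big(\p_t+\tfrac32A\big)B.
\]
Hence $|\Delta|\le\frac12B$. This improves the last bound in \eqref{boot} and completes the proof.
\end{proof}

\part{Construction of the singular solution}\label{p4}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{1. Parameters. }Fix a small $\alpha\le\alpha_0$, then $K_0=1/\alpha$ and $T=\alpha^2/K_0$. Next fix a large exponent $n$. Let $\eps_0$ be sufficiently small, and put
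\[
\eps_m=K_m^{-n}\eps_{m-1}\quad(m\ge1),\qquad\text{so that}\quad\eps_0K_m^{-2n}\le\eps_m\le\eps_0K_m^{-n}.
\]
We construct forced solutions $U_m$ on $t\le T$ from $U_{-1}=0$ by Proposition \ref{add}. For $m=0$ we take $(K,\ell,\theta)=(K_0,1,\eps_0)$. For $m\ge1$ we take $(K,\ell,\theta)=(K_m,\eps_{m-1},K_m^{-n})$. Let $\gamma_m$ be the Rayleigh ray of $U_m$ from the origin, and let $G_m,M_m$ be the quantities $G,M$ for $U_m$.

We show by induction that
\begin{align}
&\|G_m\|_\infty\le\sum_{k\le m}\eps_kK_k^C\le\min(\delta/2,\alpha^2),\label{I1}\\
&M_m(t)\le\sum_{k\le m}K_k^C\mathbf 1_{[-\eps_k,0]}(t)\quad(t<0),\qquad M_m(t)\le C_3A(t,K_m)\quad(0\le t\le T),\label{I2}\\
&\big|\nabla\p U_m(t,\gamma_m,0)-\re\big(Z(t,K_m)\mathsf H_{F=0}\big)\big|\le C_3\alpha^2A(t,K_m)\quad(0\le t\le T).\label{I3}
\end{align}
Here $C_3$ depends only on $W$, and no exponent depends on $m$, $n$ or $\eps_0$.

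\textbf{2. The first pulse. }For $m=0$ we have $F=0$ and $a=\beta=0$. Take $v_0(0)=K_0\varphi$, where $\varphi$ is a fixed real function with $\hat\varphi\in C_c^\infty(\R\setminus0)$ and $-2\kappa_0\int_0^\infty\xi^2\hat\varphi=\frac45$. By scaling, $v_0$ exists for a time comparable to $1/K_0$. On $[0,T]$ it satisfies $\|\xi^2\hat v_0\|_{L^1}\lesssim K_0$ and $I(t)=Z(t,K_0)+O(\alpha^2K_0)$. Proposition \ref{add} and \eqref{sup} give \eqref{I1}--\eqref{I3} when $\eps_0$ is small.

\textbf{3. The coefficients of the next equation. }Suppose that $U_{m-1}$ has been constructed, and let $a,\beta,F$ be given by \eqref{ab} for this background. Then $a$ and $\beta$ are linear in $\nabla\p U_{m-1}(t,\gamma_{m-1},0)$, with coefficients smooth in $F$, and $|F|\le\alpha^2$. By \eqref{I2} and \eqref{I3} we may compute them, with an error $O(\alpha^2A_-)$, at $F=0$ and for a linear Rayleigh wave \eqref{H} with $I=Z_-$.

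For such a wave $(\p_t+c\,\p_x)\nabla U=0$, so the second term of $\beta$ in \eqref{ab} vanishes. By Lemma \ref{lowhigh},
\[
a=\kappa_0v''(0)=\re Z_-,\qquad\beta=\int\nu_\pm\eta^2\hat v\,d\eta=-\re(\nu_+(0)Z_-)/\kappa_0,
\]
and $\nu_+(0)$ is imaginary. Thus \eqref{coef} holds for small $\alpha$, and Proposition \ref{cascade} provides $v_m$.

\textbf{4. The next pulse. }We check Assumption \ref{back}. We have $\int_0^TA(t,K_m)\,dt\le2\log K_m$. So the bounds on $U_{m-1}$ follow from \eqref{I1}, \eqref{I2} and the bounds on the forces $\Psi'$ of the earlier stages. The bounds on $v_m$ follow from \eqref{data}, \eqref{Gm} and \eqref{size}.

The constants in these bounds do not depend on $m$, $n$ or $\eps_0$. In particular, the exponent in the first part of \eqref{I2} is determined by the data in \eqref{D0}, because $\|\nabla\p R\|_\infty\le1$. We may therefore fix $n$ so large that Proposition \ref{add} applies for every $m\ge1$, with all errors $\preceq\theta^{1/6}$ or $\preceq\eps_m$ smaller than $K_m^{-1}$.

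On $[0,T]$ this gives $\|\p(U_m-U_{m-1})\|_\infty\le\eps_mK_m^C$ and
\begin{equation}\label{inc}
\|\nabla\p(U_m-U_{m-1})\|_\infty+\|\nabla^2\p(U_m-U_{m-1})\|\lesssim\cG_m(t)+K_m^{-1},
\end{equation}
with a constant depending only on $W$. By Proposition \ref{add}(b) and $\mathsf H_F=\mathsf H_{F=0}+O(\alpha^2)$, the left side of \eqref{I3} increases by at most $C\alpha^2\cG_m+K_m^{-1}$. These increments are summed using \eqref{Gm} and
\[
\sum_{k\geq1}K_k^{-1}\lesssim\alpha^2\lesssim\alpha^2A(t,K_0).
\]
This proves \eqref{I1}--\eqref{I3} for $m$.

\textbf{5. The limit. }Let $V_m=\p(U_m-U_{m-1})$. By Proposition \ref{add},
\[
\|V_m\|\le\eps_m^2K_m^C,\qquad\|\nabla^3V_m\|\le\eps_m^{-1}K_m^C,\qquad\|V_m\|_\infty\le\eps_mK_m^C,\qquad\|\nabla V_m\|_\infty\le K_m^C.
\]
For $m\ge1$ and $t\ge t_1>0$, \eqref{inc} and \eqref{Gm} give $\|\nabla^2V_m\|\le C(t_1)K_m^{-1/4}$. Interpolating, we find for a small $\sigma>0$, depending on $n$ but not on $\eps_0$,
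\[
\|V_m(t)\|_{\dot H^{2+\sigma}}\le C(t_1)K_m^{-(1-\sigma)/4}\big(\eps_0^{-1}K_m^{2n+C}\big)^\sigma\le C(t_1)\,\eps_0^{-\sigma}K_m^{-1/8}.
\]
The term $m=0$ is bounded by $C\eps_0^{-\sigma}$. Hence $U_m$ converges to a classical solution $U$ of \eqref{el} on $(0,T]$, with $\p U\in C((0,T];H^{2+\sigma})$. For large $n$,
\begin{equation}\label{fin}
\|\p U(T)\|\lesssim\eps_0^2,\qquad\|\p U(T)\|_{\dot H^{2+\sigma}}\lesssim\eps_0^{-\sigma},\qquad\|\p U(t)\|_\infty\lesssim\eps_0,\qquad[\p U(t)]_{C^{1/2}}\lesssim\eps_0^{1/2}.
\end{equation}

Since $|\gamma_m-\gamma_{m-1}|\le\eps_mK_m^C$, the rays converge uniformly to a Rayleigh ray $\gamma_\infty$ of $U$ with $\gamma_\infty(0)=0$. We have $A(t,K_m)\to1/t$. So \eqref{I2} and the equation give $\|\p^2U(t)\|_\infty\lesssim1/t$. Passing to the limit in \eqref{coef} and \eqref{Zb} gives
\[
\Big|t\,\p_x[c(\nabla U)](t,\gamma_\infty(t),0)-\frac45\Big|\le\frac1{100}+\alpha\le\frac1{50}.
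\]

By \eqref{w} and Sobolev embedding, $|\nabla^2w|\preceq1/r$ for each pulse. At distance at least $d>0$ from $(\gamma_\infty(t),0)$, and for large $m$, it follows that
\[
|\nabla V_m|\le\eps_mK_m^C/d+CK_m^{-1}\quad\text{uniformly for }0\le t\le T.
\]
Therefore $\nabla\p U$, and by the equation $\p_t^2U$, extends continuously to $t=0$ away from the origin.

\textbf{6. Reversing time. }With $\eps=\eps_0$ put
\[
u(t,x,y)=\eps^{-1}\,\mathsf P\,U(T-\eps t,-\eps x,\eps y),\qquad 0\le t<T_*=T/\eps.
\]
By Assumption \ref{iso}, $u$ solves \eqref{el}. Since $c(\mathsf PF\mathsf P)=c(F)$, the curve $\gamma(t)=-\eps^{-1}\gamma_\infty(T-\eps t)$ is a Rayleigh ray of $u$. Part (a) is \eqref{fin} after rescaling, and parts (b) and (c) follow from step \textbf{5}. The lower bound on $\|\p^2u\|_\infty$ is a consequence of \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $2\le s<3$. Let $u$ be as in Theorem \ref{main} and let $\Lambda=T/(\eps t_0)$, which exceeds $1$ for small $\eps$. Then $\Lambda^{-1}u(\Lambda t,\Lambda x,\Lambda y)$ solves \eqref{el} and blows up at time $t_0$. Its initial strain and velocity have $H^{s-1}$ norm at most $C\eps\Lambda^{s-2}=C(t_0)\eps^{3-s}$, which tends to $0$ with $\eps$.
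\end{proof}

\end{document}
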